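\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\sph{\mathbb{S}^{d-1}}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\FF{\mathbb F}
\def\CH{\mathcal H}
\def\la{\langle}
\def\ra{\rangle}
\def\LP{\mathrm{LP}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\sech{\operatorname{sech}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Spherical designs and the linear programming bound]
{Spherical designs and the linear programming bound in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every $\tau>0$ and all large $d$, a spherical $t$-design in $\sph$ with $t\ge\tau d$ is shown to have at least $e^{(R(\tau)+\varepsilon)d}$ points. Here $\varepsilon=\varepsilon(\tau)>0$, and $R(\tau)$ is the exact exponent of the linear programming bound of Delsarte, Goethals and Seidel, which was recently determined by Salmon. The linear programming bound therefore falls short by an exponential factor. The result holds for all positive cubature formulas, and it extends to the real, complex and quaternionic projective spaces.
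\end{abstract}

\maketitle

\section{Introduction}

Denote by $\sigma$ the rotation invariant probability measure on the unit sphere $\sph$ of $\RR^d$. A finitely supported probability measure $\mu$ on $\sph$ is called a \emph{weighted $t$-design}, or a positive cubature formula of degree $t$, if $\int P\,d\mu=\int P\,d\sigma$ for all polynomials $P$ of degree at most $t$. When the weights are equal, its support is a \emph{spherical $t$-design}. We write $N(d,t)$ for the least number of points of a weighted $t$-design.

Put $s=(1-\la x,y\ra)/2$, and let $R_k(s)$ be the Gegenbauer polynomial of degree $k$ for $\sph$, normalized by $R_k(0)=1$. The classical lower bound is due to Delsarte, Goethals and Seidel \cite{DGS}. If
\[
f=\sum_{k\ge0}f_kR_k\ge0\ \text{ on }[0,1],\qquad f_0>0,\qquad f_k\le0\ \text{ for }k>t,
\]
then $f(0)\sum_x\mu(\{x\})^2\le\iint f\,d\mu\,d\mu\le f_0$, so that $N(d,t)\ge f(0)/f_0$. The supremum $\LP(d,t)$ of these ratios is the \emph{linear programming bound}.

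For fixed $d$, this bound has the correct order $t^{d-1}$ by \cite{BRV}; see \cite{Sam} for earlier limitations of the method. Suppose instead that $t/d\to\tau\in(0,\infty)$, and let $H(z)=(1+z)\log(1+z)-z\log z$. The polynomial used in \cite{DGS} gives the exponent $H(\tau/2)$, and the function of Yudin \cite{Y} gives $\log(1+2\tau)$. Following the advances on sphere packings and codes in \cite{O,S1}, Salmon \cite{S2} proved that, locally uniformly in $\tau$,
\begin{equation}\label{eq:R}
\lim\frac{\log\LP(d,t)}{d}=R(\tau):=\min_{L>0}\Big[\log\sum_{j\ge0}e^{-Lj(j+1)/2}+\frac{L\tau(\tau+1)}2\Big],
\end{equation}
and that $R(\tau)$ exceeds both earlier exponents. As far as we know, this is the best lower bound for $N(d,t)$ in this regime. No choice of $f$ can improve it, which leaves open whether $R(\tau)$ is the true exponent of $N(d,t)$.

We shall show that it is not, for any $\tau>0$. The inner products of a design near the bound \eqref{eq:R} must oscillate, with a local frequency that is largest at $\la x,y\ra=0$ and strictly smaller nearby. On the other hand, such an oscillation forces sums of points of the design to cluster like the points of a lattice, and then the frequency cannot vary. Comparing the two statements shows that a certain exponential sum over any design is exponentially small. This is a new constraint, which we add to the linear program.

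Several of our tools have recent precedents. Mellin transforms and harmonic majorants were applied to the Euclidean linear program in \cite[Chapter 1]{O}. Kernels built from moving subspaces were introduced for codes in \cite[Chapter 2]{O}. Moving states, subharmonic bounds and an elliptic parameter are used for designs in \cite{S2}. We need more than the value \eqref{eq:R}, so we prove the versions that we use; no novelty is claimed for the exponent $R(\tau)$.

The results are stated in Section 2. Section 3 collects what the linear program says about an arbitrary design. The new constraint and the proofs of the results are in Section 4.

\section{Main Results}

\begin{thm}\label{thm:main}
For every $\tau>0$ there is an $\varepsilon>0$ such that, for all large $d$ and all $t\ge(\tau-\varepsilon)d$, every weighted $t$-design $\mu$ on $\sph$ satisfies
\[
\sum_x\mu(\{x\})^2\le e^{-(R(\tau)+\varepsilon)d}.
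\]
In particular, $N(d,t)\ge e^{(R(\tau)+\varepsilon)d}$.
\end{thm}

Since $R$ is continuous, \eqref{eq:R} and compactness give the following.

\begin{cor}\label{cor:LP}
For $0<\tau_1<\tau_2$ there is an $\varepsilon>0$ such that $N(d,t)\ge e^{\varepsilon d}\,\LP(d,t)$ for all large $d$ and all $t$ with $\tau_1d\le t\le\tau_2d$.
\end{cor}

Next let $\FF$ be the real numbers, the complex numbers or the quaternions, and let $m=\dim_\RR\FF$. Weighted $t$-designs on the projective space of lines in $\FF^n$ are defined by means of polynomials of degree at most $t$ in the entries of $xx^*$. They correspond to isometric embeddings of $\ell_2^n$ into $\ell_{2t}^N$ over $\FF$, and Yudin's bound was extended to them in \cite{Ly}. Let $N_\FF(n,t)$ be their least size and $\LP_\FF(n,t)$ their linear programming bound.

\begin{thm}\label{thm:proj}
For every $\tau>0$ there is an $\varepsilon>0$ such that, if $2t/(mn)\to\tau$, then for all large $n$,
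\[
N_\FF(n,t)\ge e^{(R(\tau)+\varepsilon)mn}\qquad\text{and}\qquad N_\FF(n,t)\ge e^{\varepsilon n}\,\LP_\FF(n,t).
\]
\end{thm}

The proofs use compactness, and we do not compute $\varepsilon$.

\section{Mellin transforms of Gegenbauer expansions}

From now on $\tau$ is fixed, $d\to\infty$ along a sequence, and $t/d\to\tau$. We put
\[
\nu=(d-1)/2,\qquad \rho=2R(\tau),\qquad K_0=1+2\tau,\qquad \xi=\la x,y\ra=1-2s .
\]
The notation $X\lesssim Y$ means $|X|\le e^{o(\nu)}Y$, uniformly in the running variables. Auxiliary parameters are fixed before $d\to\infty$, and $c,C$ are positive constants independent of $d$. An index $k$ is paired with $\kappa=1+k/\nu$.

The distribution of $s$ under $\sigma$, again denoted by $\sigma$, has the density $\sigma'(s)=\Gamma(2\nu)\Gamma(\nu)^{-2}(s(1-s))^{\nu-1}$. Moreover, $R_k={}_2F_1(-k,k+2\nu-1;\nu;s)$, and $\Delta R_k=-\lambda_kR_k$ with $\lambda_k=k(k+d-2)$.

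Let $\CH$ be the half-plane of all $\omega=a+ib$ with $a>0$. If $\sum|f_k|<\infty$, the Pfaff--Saalsch\"utz formula gives
\begin{equation}\label{eq:mellin}
\int_0^1s^{\nu(\omega-1)}f\,d\sigma=Z(\omega)W_f(\omega),\qquad W_f=\sum_kf_kB_k,
\end{equation}
where
\[
Z(\omega)=\frac{\Gamma(2\nu)\Gamma(\nu\omega)}{\Gamma(\nu)\Gamma(\nu\omega+\nu)},\qquad
B_k(\omega)=\prod_{j<k}\frac{1+j/\nu-\omega}{1+j/\nu+\omega}.
\]
Thus $W_f(0)=f(0)$ and $W_f(1)=f_0$. In $\CH$, $|B_k|$ decreases with $k$, and $|B_k|=1$ on the imaginary axis. By Mellin inversion, for every $a>0$,
\begin{equation}\label{eq:inv}
f(s)=\frac{\nu}{2\pi s\sigma'(s)}\int_\RR Z(\omega)W_f(\omega)s^{\nu(1-\omega)}\,db .
\end{equation}
Define
\[
\zeta(\omega)=-\int_0^1\log\Big|\frac{\omega+v}{1+v}\Big|\,dv,\qquad
g_\kappa(\omega)=\int_1^\kappa\log\Big|\frac{v+\omega}{v-\omega}\Big|\,dv .
\]
By Stirling's formula, $Z\lesssim(1+1/|\omega|)e^{\nu\zeta}$ in $\CH$, and $\nu^{-1}\log|Z|\to\zeta$ locally uniformly. Also $\nu^{-1}\log|B_k|=-g_\kappa+o(1)$ for bounded $\kappa$, locally uniformly away from $[1,\kappa]$.

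Let $L$ attain the minimum in \eqref{eq:R}, and put $z_n=(e^{nL}-1)^{-1}$. Gauss' identity $\sum_{j\ge0}x^{j(j+1)/2}=\prod_{n\ge1}(1-x^n)^{(-1)^n}$ and its logarithmic derivative give
\begin{equation}\label{eq:gauss}
R(\tau)=\sum_{n\ge1}(-1)^{n-1}H(z_n),\qquad K_0^2=\sum_{j\in\ZZ}\sech^2(jL/2).
\end{equation}
Consider
\[
\omega(\eta)=\lim_{J\to\infty}\sum_{|j|\le J}\tanh\frac{\eta+jL}2,\qquad
q(\eta)=\omega(\eta+i\pi)-\omega(\eta)=\sum_{j\in\ZZ}\frac2{\sinh(\eta+jL)} .
\]
The function $\omega$ is odd and $\omega(\eta+L)=\omega(\eta)+2$. Its real part is therefore $0$ and $1$ on the two boundary circles of the cylinder $\{0<\Re\eta<L/2\}/2\pi i\ZZ$. Its only pole in the closed cylinder is a simple one at $i\pi$. By the argument principle, it maps the cylinder conformally onto $\Omega=\CH\setminus I$, where $I=[1-ib_0,1+ib_0]$ is a vertical slit. This is the classical map of Villat. The segment $(0,L/2)$ goes to $(0,1)$.

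We regard $q$ and
\[
S=\frac{1-\omega}{q},\qquad K^2=\omega(\omega+q),\qquad E=\frac{1+\omega}{\omega}S=\frac{1-\omega^2}{K^2-\omega^2}
\]
as functions on $\Omega$. On the circle $\eta=L/2+i\phi$, pairing the terms $j$ and $-1-j$ gives
\begin{equation}\label{eq:slit}
\omega=1+2i\Sigma_+\sin\phi,\qquad q=-2i(\Sigma_++\Sigma_-)\sin\phi,\qquad S=\frac{\Sigma_+}{\Sigma_++\Sigma_-},
\end{equation}
where $\Sigma_\pm=\sum_{j\ge0}(\cosh(j+\frac12)L\pm\cos\phi)^{-1}$. As $\phi$ runs over $[0,\pi]$, the point $\omega$ goes up the left side of $I$ and down the right side, while $S$ increases from some $s_0<1/2$ to $1-s_0$. Hence the left and right boundary values satisfy $S_-<S_+$ in the interior of $I$. The value $\phi=\pi/2$ corresponds to an interior point of the left side,
\[
\omega_*=1+2ip_0,\qquad p_0=\sum_{j\ge0}\sech(j+\tfrac12)L,\qquad S_-(\omega_*)=\tfrac12 .
\]

We also need a product formula. Let $u_n=z_n(1+z_n)$, $\gamma_j=2u_{2j}\cosh jL$ and $u=1/(4\sinh^2\eta)$. Then
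\begin{equation}\label{eq:prod}
\tfrac12q\sinh\eta=1+\sum_{j\ge1}\frac{\gamma_j}{u_{2j}-u}=\prod_{i\ge1}\frac{u-u_{2i-1}}{u-u_{2i}} .
\end{equation}
The first equality follows by pairing $j$ and $-j$. For the second, truncate the sum at $j=r$. The resulting rational function has one zero $u_i'$ in each interval $(u_{2i},u_{2i-2})$, $i\le r$, where $u_0=\infty$. The full sum increases on this interval and vanishes at $u_{2i-1}$. Hence $u_i'\to u_{2i-1}$ as $r\to\infty$, and the finite products converge to the stated one.

\begin{lem}\label{lem:V}
\textup{(i)} $0<\arg S<\pi/2$ in the upper half of $\Omega$. The function $S$ maps $(0,1)$ onto $(0,s_0)$ and $(1,\infty)$ onto $(1-s_0,1)$, with $S'>0$. On $[0,1]$, $K$ decreases strictly from $K_0$ to $1$.

\textup{(ii)} The function $V(\omega)=\rho+\Re\int_0^\omega\log E\,d\omega$ is harmonic in $\Omega$, continuous and subharmonic in $\CH$, and equal to $\rho$ on the imaginary axis. It extends harmonically across this axis and across $\infty$.

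\textup{(iii)} The function $U=V+\zeta$ vanishes on $I$, and $U(a+ib)\le U(a)$. Moreover, $V(a)\ge c\min\{|a-1|,1\}$ for $a>0$, and $V+g_{K_0}=\rho+O(|\omega|^3)$ near $0$.
\end{lem}

\begin{proof}
The function $q$ is elliptic of order two, with periods $L$ and $2\pi i$. Its zeros $L/2$ and $L/2+i\pi$ are those of $1-\omega$. Hence $E$ is holomorphic and zero-free on the closed cylinder. It is real for $\Re\eta=0$, and so positive there. Thus $\log E$ is single-valued.

The bounded harmonic function $\arg S$ vanishes on the real axis and on $I$, and it equals $\arg(\omega/(1+\omega))$ on the imaginary axis. The maximum principle and Hopf's lemma give the statements about $S$. Next apply
\[
\tanh\alpha\coth\beta+\coth\alpha\tanh\beta=2+2\tanh(\alpha-\beta)(\coth2\beta-\coth2\alpha)
\]
to the product of the partial sums for $\omega(\eta)$ and $\omega(\eta+i\pi)$. In the limit,
\[
K^2=K_0^2-8\sum_{j\ge1}j\sinh2jL\Big[\frac1{\cosh2jL-\cosh2\eta}-\frac1{\cosh2jL-1}\Big],
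\]
where the value at $\eta=0$ comes from \eqref{eq:gauss}. This proves (i).

The form $\log E\,d\omega$ is holomorphic near the circle $\Re\eta=0$ and purely imaginary along it. So $V$ is single-valued, equals $\rho$ on that circle, and extends across it. Since $dU=\Re(\log S\,d\omega)$, the function $U$ is constant on $I$ and decreases in $|b|$. The inequality $S_-<S_+$ shows that $V$ is subharmonic across $I$.

To find the constant, we compute
\[
\rho-V(1)=\int_0^1\log q\,d\omega+\int_0^1\log\frac{\omega}{1-\omega^2}\,d\omega .
\]
Since $|q|$ is even and $L$-periodic in $\eta$, the first integral unfolds to $\int_0^1\log|q|\,dv$, where $v=\tanh(\eta/2)$. Insert \eqref{eq:prod}. The factor $2/\sinh\eta=(1-v^2)/v$ cancels the second integral. With $v_n=\tanh(nL/4)$, the remaining factors contribute, with alternating signs,
\[
\int_0^1\log\Big|1-\frac{u_n}{u}\Big|\,dv=\int_0^1\log\frac{|v_n^2-v^2|(1-v_n^2v^2)}{v_n^2(1-v^2)^2}\,dv=2H(z_n).
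\]
Termwise integration is allowed because the $n$th integrand has $L^1$ norm $O(\sqrt{u_n})$. By \eqref{eq:gauss}, $V(1)=0$, and so $U=0$ on $I$.

Finally, $E<1$ on $(0,1)$ and $E>1$ on $(1,\infty)$, with the one-sided limits $2s_0$ and $2-2s_0$ at $1$. This gives the lower bound for $V(a)$. The function $V+g_{K_0}$ is the real part of a primitive of $\log\frac{K_0^2-\omega^2}{K^2-\omega^2}=O(\omega^2)$.
\end{proof}

We now define two profiles, one for the values of a function and one for its coefficients. For $0<s<1$, let
\[
\Pi(s)=\min_{a>0}\,[U(a)-(a-1)\log s]-\log4s(1-s).
\]
The minimum is attained at $a(s)=S^{-1}(s)$ if $s\notin[s_0,1-s_0]$, and at $a(s)=1$ otherwise. The minimum of $\zeta(a)-(a-1)\log s$ is $\log4s(1-s)$. Therefore $V(a(s))\le\Pi(s)\le V(s/(1-s))$, and $\Pi$ is continuous on $[0,1]$ with $\Pi(0)=\Pi(1)=\rho$. For $\kappa\ge1$, let
\[
\Theta(\kappa)=\inf_{0<a<1}[V(a)+g_\kappa(a)],\qquad
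V^*(\omega)=\max_{1\le\kappa\le K_0}[\Theta(\kappa)-g_\kappa(\omega)].
\]
The function $\Theta$ is continuous, $\Theta(1)=0$, and $\Theta=\rho$ on $[K_0,\infty)$. For $1<\kappa<K_0$ the infimum is attained only at $a_\kappa=K^{-1}(\kappa)$, and $\Theta'(\kappa)=\log\frac{\kappa+a_\kappa}{\kappa-a_\kappa}$.

Let $\Gamma_\kappa$ be the circle with diameter $[a_\kappa,\kappa^2/a_\kappa]$. These circles are nested and fill $\CH\setminus\{1\}$. The $\kappa$-derivative of $\Theta(\kappa)-g_\kappa(\omega)$ is positive for $\omega$ outside $\Gamma_\kappa$ and negative inside. Consequently,
\begin{equation}\label{eq:circle}
V^*=\Theta(\kappa)-g_\kappa\quad\text{on }\Gamma_\kappa ,
\end{equation}
and $\kappa$ is the only maximizer there.

The next lemma supplies nearly optimal kernels. It combines moving subspaces, as in \cite{O,S2}, with the Dirichlet eigenvalue argument of \cite{Y}.

\begin{lem}\label{lem:F}
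There are polynomials $F=\sum F_kR_k$ and numbers $0\le\lambda\le(1-1/d)\lambda_{t+1}$ such that
\[
F\ge0,\quad F_k\ge0,\quad F_0=1,\quad(\lambda+\Delta)F\ge0,\quad F(0)=e^{\nu(\rho+o(1))}.
\]
\end{lem}

\begin{proof}
Fix $r$, and write the zeros of the truncation of \eqref{eq:prod} as $u_i'=z_i'(1+z_i')$. Then $z_1'>z_2>z_2'>z_4>\dots>z_r'>z_{2r}$. We move these $2r$ numbers slightly to make them algebraically independent. This changes the limits below by an arbitrarily small amount, which we omit from the notation.

Let $\mathcal V$ be the irreducible representation of $SO(d)$ with highest weight $l=(l_1,\dots,l_r,0,\dots,0)$, $l_i=\lfloor z_i'd\rfloor$. Its restriction to $SO(d-1)$ is the multiplicity-free sum of the representations $\mathcal W_m$ whose highest weights $m$ interlace $l$. Let $P_m$ be the corresponding projections. Let $J_{ab}$ be the skew-Hermitian generators, and put $J_a=J_{ad}$ for $a<d$. By Schur's lemma,
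\[
\sum_aP_mJ_aP_{m'}J_a^*P_m=\theta(m,m')P_m,\qquad\theta(m,m')\ge0 .
\]
The quantity $\theta(m,m')\dim\mathcal W_m$ is symmetric, and it vanishes unless $m'=m\pm e_j$ with $j\le r$. The sum $\sum_{m'}\theta(m,m')$ is the difference of the Casimir eigenvalues,
\[
C(m)=\sum_il_i(l_i+d-2i)-\sum_jm_j(m_j+d-1-2j).
\]
For $X=\sum c_mP_m$ and $x=ge_d$, put $X_x=gXg^{-1}$. At $x=e_d$,
\begin{equation}\label{eq:gen}
\Delta_xX_x=\sum_a[J_a,[J_a,X]]=2\sum_{m,m'}\theta(m,m')(c_{m'}-c_m)P_m .
\end{equation}

We find $\theta$ on the box $\mathcal M=\{m:|m_j-z_{2j}d|\le\sqrt d\}$ by the method of characteristic identities \cite{BG}. With the appropriate sign, the Hermitian matrix $M=\pm(J_{ab})$ acts on a component $\mathcal V'$ of $\CC^d\otimes\mathcal V$ as $\frac12(\mathrm{Cas}\,\mathcal V'-\mathrm{Cas}\,\mathcal V-d+1)$. Its eigenvalues are thus
\begin{equation}\label{eq:zeros}
l_i-i+1\quad(i\le r+1),\qquad -l_i-d+i+1\quad(i\le r).
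\end{equation}
The upper left block of $M$ is the analogous matrix for $SO(d-1)$. By the Schur complement formula, the compression of $(z-M)^{-1}$ to $e_d\otimes\mathcal W_m$ is the scalar $1/\Phi(z)$, where
\[
\Phi(z)=z-\sum_{j\le r}\Big[\frac{\theta(m,m-e_j)}{z-m_j+j}+\frac{\theta(m,m+e_j)}{z+m_j+d-j-1}\Big].
\]
So the zeros of $\Phi$ are among the numbers \eqref{eq:zeros}.

Expansion at infinity shows that the sum of the squares of the zeros of $\Phi$ exceeds that of its poles by $2C(m)$. Direct calculation gives the same difference for the full list \eqref{eq:zeros} and the $2r$ possible poles. Hence the missing zeros and the missing poles, which are equal in number, have equal sums of squares. After division by $d^2$, algebraic independence shows that none is missing for large $d$. Thus
\[
\frac{\Phi(dz)}d\to z\prod_{i\le r}\frac{u-u_i'}{u-u_{2i}}=z\Big(1-\sum_{j\le r}\frac{\gamma_j}{u-u_{2j}}\Big),\qquad u=z(z+1).
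\]
Taking residues, we obtain, uniformly on $\mathcal M$,
\[
\frac{\theta(m,m-e_j)}{d^2}\to\frac{\gamma_jz_{2j}}{1+2z_{2j}},\qquad
\frac{\theta(m,m+e_j)}{d^2}\to\frac{\gamma_j(1+z_{2j})}{1+2z_{2j}} .
\]

Let $\lambda$ be the least Dirichlet eigenvalue on $\mathcal M$ of the negative of the generator \eqref{eq:gen}. The test vector $c_m=(\dim\mathcal W_m)^{-1/2}$ and \eqref{eq:gauss} give
\[
\limsup\frac\lambda{d^2}\le2\sum_{j\le r}\gamma_j(1-\sech jL)=\frac12\sum_{j\le r}\sech^2\frac{jL}2<\tau(\tau+1)=\lim\frac{\lambda_{t+1}}{d^2}.
\]
Take a nonnegative eigenvector $(c_m)$, extended by zero. Then $X_x$ and $(\lambda+\Delta_x)X_x$ are positive semidefinite. Hence $F=\dim\mathcal V\cdot\tr(X_xX_y)/(\tr X)^2$ has the first four properties. By the Cauchy--Schwarz inequality and Weyl's dimension formula,
\[
F(0)\ge\frac{\dim\mathcal V}{\sum_{m\in\mathcal M}\dim\mathcal W_m}=\exp\Big(d\sum_{i\le r}[H(z_i')-H(z_{2i})]+o(d)\Big).
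\]
By Fatou's lemma, the lower limit of the last sum as $r\to\infty$ is at least $R(\tau)$. Let $r$ grow slowly with $d$. If $F(0)$ is too large, replace $F$ by a convex combination of $F$ and $1$.
\end{proof}

\begin{lem}\label{lem:profile}
\textup{(i)} If $s\in(0,s_0]\cup[1-s_0,1)$ and $J$ is a neighborhood of $s$, then $\int_JF\,d\sigma\gtrsim(4s(1-s))^\nu e^{\nu\Pi(s)}$.

\textup{(ii)} If $1<\kappa\le K_0$, there are indices $j$ with $1+j/\nu\to\kappa$ and $F_j\gtrsim e^{\nu\Theta(\kappa)}$.

\textup{(iii)} $V\le V^*$ in $\CH$, and $V(\omega_*)<V^*(\omega_*)$.
\end{lem}

\begin{proof}
We have $|W_F|\le F(0)$ on the imaginary axis and $|ZW_F|\le1$ on $I$. By the maximum principle, $W_F\lesssim e^{\nu V}$. The inequality $(\lambda+\Delta)F(0)\ge0$ gives $\sum_{k\le t}F_k\ge F(0)/d$, so that $W_F(a)\ge B_t(a)F(0)/d$ for $0<a<1$.

Let $v$ be an $L^1_{\rm loc}$ limit point of the subharmonic functions $\nu^{-1}\log|W_F|$ (see \cite[Theorem 4.1.9]{H1}). Then $v\le V$ and $v(a)\ge\rho-g_{K_0}(a)=V(a)-O(a^3)$. Hopf's lemma at $0$ forces $v=V$.

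Since $F\ge0$, the function $\log(ZW_F)(a)$ is convex, and $|ZW_F(a+ib)|\le ZW_F(a)$. It follows that
\begin{equation}\label{eq:real}
\nu^{-1}\log W_F(a)\to V(a),\qquad a>0 .
\end{equation}
By \eqref{eq:mellin}, the normalized measures $s^{\nu(a-1)}F\,d\sigma$ therefore concentrate at $e^{U'(a)}=S(a)$ for $a\ne1$. This is the G\"artner--Ellis argument \cite[Theorem 2.3.6]{DZ}. It proves (i), the endpoints following by continuity.

For $0<a<1$ we have $F_kB_k(a)\le W_F(a)$, and so $F_k\lesssim e^{\nu\Theta(\kappa)}$. Also $\sum_{k>t}F_k|B_k|\le F(0)|B_t|$. The function $\Theta(\kappa)-g_\kappa(a)$ attains the value $V(a)$ only at $\kappa=K(a)$. Hence \eqref{eq:real} implies (ii), the endpoint again following by continuity.

The same bounds give $W_F\lesssim e^{\nu V^*}$ at nonreal points, so that $V\le V^*$. The maximizer in \eqref{eq:circle} is unique, so $V^*$ is differentiable at $\omega_*$. The function $V$ has a convex corner there, and it cannot touch $V^*$ from below.
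\end{proof}

\begin{lem}\label{lem:inv}
\textup{(i)} For $e^{-\nu}\le s<1$ and $a=a(s)$,
\[
\frac{s^{\nu(1-a)}}{s\sigma'(s)}\int_\RR|Z(\omega)|e^{\nu V(\omega)}\,db\lesssim e^{\nu\Pi(s)} .
\]

\textup{(ii)} Let $W$ be holomorphic and bounded by $e^{C\nu}$ in a fixed neighborhood of $\overline\CH$ in the Riemann sphere. Then $W=W_f$, where
\begin{equation}\label{eq:coef}
f_k=\frac{2\kappa-1/\nu}{2\pi i}\oint\frac{W(\omega)\,d\omega}{B_k(\omega)(\omega-\kappa)(\omega+\kappa-1/\nu)}
\end{equation}
and the contour surrounds $[1,\kappa]$ in $\CH$. For each $C_1$ there is a $C_2$ with $\sum_{k>C_2\nu}k^2|f_k|\le e^{-C_1\nu}$. If $W\lesssim e^{\nu(V^*+\Lambda)}$ in $\overline\CH$ for a real number $\Lambda$, then $f_k\lesssim e^{\nu(\Theta(\kappa)+\Lambda)}$.
\end{lem}

\begin{proof}
For $|b|\le C(1+a)$ use $U(a+ib)\le U(a)$. For larger $|b|$ use the boundedness of $V$ and $\zeta(a+ib)\le\zeta(a)-\log(|b|/(1+a))$. The integral in (i) is then $\lesssim(1+a+|\log a|)e^{\nu U(a)}$. Since $a(s)\asymp s/(1-s)$ and $s\sigma'(s)=e^{o(\nu)}(4s(1-s))^\nu/(1-s)$, part (i) follows.

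If $W=B_m$, the right side of \eqref{eq:coef} is $\delta_{mk}$. Indeed, the integrand has no pole inside the contour for $m>k$, and none outside for $m<k$.

For general $W$ and $k\ge1$, the contour can be moved across the imaginary axis to a fixed circle in the left half-plane. There $|1/B_k(\omega)|=|B_k(-\omega)|\le\kappa^{-c\nu}$, and the last factor in the denominator cancels a zero of $1/B_k$. This gives the tail estimate. The bounded function $W-W_f$ has all its integrals \eqref{eq:coef} equal to zero, so it vanishes at every point $1+j/\nu$. These points violate the Blaschke condition, and hence $W=W_f$.

For the last statement, integrate over $\Gamma_{\kappa'}$ with $\kappa'$ slightly larger than $\kappa$ and use \eqref{eq:circle}. If $\kappa$ is close to $K_0$ or larger, integrate over the imaginary axis.
\end{proof}

Let $\mu$ be a weighted $t$-design, and let $\alpha,\beta$ be functions on $\sph$ of modulus at most $1$. Denote by $A^{\alpha,\beta}$ the image of $\alpha(x)\overline{\beta(y)}\,d\mu(x)\,d\mu(y)$ under $s$, and put $A^{\alpha,\beta}_k=\int R_k\,dA^{\alpha,\beta}$. We write $A=A^{1,1}$. Thus $|A^{\alpha,\beta}|\le A$, $A_k\ge0$, and $A_k=0$ for $1\le k\le t$.

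\begin{lem}\label{lem:design}
We have $\int e^{\nu\Pi}\,dA\lesssim1$, and $A^{\alpha,\beta}_k\lesssim e^{-\nu\Theta(\kappa)}$ for $k\le C\nu$.
\end{lem}

\begin{proof}
Integrating $(\lambda+\Delta)F\ge0$ against $A$ gives $(\lambda_{t+1}-\lambda)\sum_{k>t}F_kA_k\le\lambda$. Hence $\int F\,dA\le d$. Let $F_\delta$ be the average of $F$ over caps of radius $\delta$. Its coefficients are at most $F_k$, so $\int F_\delta\,dA\le d$ as well.

Let $s=\sin^2(\theta/2)$ be as in Lemma \ref{lem:profile}(i). A cap of radius $\delta$, centered at a polar angle within $\delta^2$ of $\theta$, has measure $\lesssim\delta^d$. It contains a fraction $\gtrsim e^{-C\delta d}(\delta/\sin\theta)^d$ of each parallel whose polar angle is within $\delta^2$ of $\theta$. Thus $F_\delta\gtrsim e^{\nu\Pi(s)-C\delta d}$ near $s$, and a fixed neighborhood of $s$ has $A$-measure $\lesssim e^{-\nu\Pi(s)+C\delta d}$.

For $s=0$ or $s=1$, use the parallel at distance $\delta-2\delta^2$ from the pole and the continuity of $\Pi$. For $s_0<s<1-s_0$, $s\ne1/2$, use the kernel for a smaller $\tau'$ with $s_0(\tau')=\min\{s,1-s\}$. Such a $\tau'$ exists since $s_0(\tau')\to1/2$ as $\tau'\to0$, and it gives the same value of $\Pi(s)$. Finally, $\Pi(1/2)=0$. The first estimate follows by compactness.

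For the second, we may take $\beta=\alpha$ by the Cauchy--Schwarz inequality, and we may assume that $\kappa$ converges. The limit $1$ is trivial. Suppose that the limit lies in $(1,K_0]$, and take $j$ from Lemma \ref{lem:profile}(ii). The polynomial $G=(1-s)^{|j-k|}F$ has nonnegative coefficients, and $0\le G\le F$. The three-term recurrence gives $G_k\ge c^{|j-k|}F_j\gtrsim F_j$. Since all $A_n^{\alpha,\alpha}\ge0$,
\begin{equation}\label{eq:Gk}
G_kA^{\alpha,\alpha}_k\le\int G\,dA^{\alpha,\alpha}\le\int F\,dA ,
\end{equation}
which proves the estimate.

If the limit is $1+2\tau'>K_0$, use the kernel $F'$ for $\tau'$, and put $\rho'=2R(\tau')$. The maximum principle gives $W_{F'}\lesssim e^{\nu(V+\rho'-\rho)}$. By \eqref{eq:inv} and Lemma \ref{lem:inv}(i), $F'\lesssim e^{\nu(\Pi+\rho'-\rho)}$; for $s<e^{-\nu}$ use $F'\le F'(0)$. Hence $\int F'\,dA\lesssim e^{\nu(\rho'-\rho)}$. Now \eqref{eq:Gk}, with $G_k\gtrsim e^{\nu\rho'}$, gives $A_k^{\alpha,\alpha}\lesssim e^{-\nu\rho}$.
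\end{proof}

The last lemma of this section turns a local holomorphic function into a global one. Let $\mathcal N$ be a disc in the Riemann sphere that contains $\overline\CH$ and lies compactly in the region where $V$ is subharmonic.

\begin{lem}\label{lem:glue}
Let $D\subset\mathcal N$ be a closed rectangle, and let $W^\flat$ be holomorphic on $D$. Suppose that $W^\flat\lesssim e^{\nu v}$, where $v$ is continuous on $D$ and $v\le V+\Lambda$ on $\partial D$. Then there is a holomorphic $W$ on $\mathcal N$ with $W-1_DW^\flat\lesssim e^{\nu(V+\Lambda)}$.
\end{lem}

\begin{proof}
Let $\chi$ be supported in $D$, equal to $1$ outside a collar of width $1/\nu$, and with gradient $O(\nu)$. We work on a slightly larger disc, in the coordinate $(\omega-1)/(\omega+1)$. H\"ormander's theorem \cite[Theorem 4.4.2]{H2} gives a solution of $\bar\partial w=W^\flat\bar\partial\chi$ with
\[
\int|w|^2e^{-2\nu V}\le C\int|W^\flat\bar\partial\chi|^2e^{-2\nu V}\lesssim e^{2\nu\Lambda}.
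\]
The Cauchy--Pompeiu formula on discs of radius $1/\nu$ and the uniform continuity of $V$ give $w\lesssim e^{\nu(V+\Lambda)}$. Take $W=\chi W^\flat-w$.
\end{proof}

\section{Exponential sums over a design}

We begin with an upper bound at frequencies just below $p_0$. The cubic term is what matters.

\begin{prop}\label{prop:cubic}
There are $c,h_0>0$ such that, uniformly in $\alpha,\beta$ and for $h$ in compact subsets of $(0,h_0]$,
\[
\int e^{2i\nu(p_0-h)\xi}\,dA^{\alpha,\beta}\lesssim e^{-\nu(h^2+ch^3)} .
\]
\end{prop}

\begin{proof}
Let $p=p_0-h$ and $\varphi=e^{2i\nu p\xi}$. The integrand of \eqref{eq:mellin} for $\varphi$ has the exponent $\omega\log s+\log4(1-s)+2ip\xi$. Its critical points satisfy
\begin{equation}\label{eq:saddle}
\frac\omega s-\frac1{1-s}=4ip .
\end{equation}
At $(\omega,p)=(\omega_*,p_0)$, the point $s=1/2$ is a nondegenerate critical point and the only maximum of the modulus on $[0,1]$. Hence, near $(\omega_*,p_0)$, the saddle point method gives $ZW_\varphi\lesssim e^{\nu\Re\Psi}$, where $\Psi(\omega,p)$ is the critical value.

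At $(\omega_*,p_0)$ we have $\partial_\omega\Psi=\log\frac12$ and $\partial_\omega^2\Psi=1/(1+\omega_*)$, which has positive real part. It follows that $\Re\Psi(1+ib,p)\le-c(b-2p)^2$ nearby.

Continue $S$ analytically across $I$ from the left, and let $\psi$ be a primitive of $\log S$ with $\Re\psi=U$ on the left. Then $\psi'(\omega_*)=\log\frac12$, and $\psi''(\omega_*)$ is purely imaginary. So $\Psi-\psi$ has a unique critical point $\omega(p)$ near $\omega_*$. Let $\Lambda(p)$ be the real part of its critical value; thus $\Lambda(p_0)=0$.

We expand $\Lambda$. By \eqref{eq:slit}, $\xi=1-2S$ is a local coordinate at $\omega_*$, and $P=iq/4$ is a real analytic even function of it. As a function of $\phi$, $P$ is positive on $(0,\pi)$, zero at the endpoints, and symmetric about $\pi/2$. Since $q$ has order two, $P$ has a nondegenerate maximum at $\pi/2$. Thus
\[
P=p_0-c_0\xi^2+O(\xi^4),\qquad c_0>0 .
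\]
At $\omega(p)$, equation \eqref{eq:saddle} holds with $s=S$ and $\omega=1+4iPS$. It becomes $P(\xi)-i\xi/(1-\xi^2)=p$. Its solution is $\xi=iv$, with $v$ real and $p-p_0=v+c_0v^2+O(v^3)$. Since $\Lambda'(p)=\Re(2i\xi)=-2v$, we obtain
\begin{equation}\label{eq:Lambda}
\Lambda=-h^2-\tfrac23c_0h^3+O(h^4),\qquad \Re\omega(p)=1-2p_0h+O(h^2).
\end{equation}

Fix a small $\ell>0$, let $h$ be much smaller than $\ell^2$, and put
\[
D=\{\Re\omega(p)\le a\le1+h,\ |b-2p_0|\le\ell\}.
\]
We claim that $\Re\Psi-U\le\Lambda$ on $\partial D$. On the left side, this function is concave in $b$ with maximum $\Lambda$. On the horizontal sides it is at most $-c\ell^2+O(h)$. On the right side it is at most $-ch$, since $S_+(\omega_*)>1/2$. This proves the claim. Inside $D$ the function is at most $Ch$.

Lemmas \ref{lem:glue} and \ref{lem:inv}(ii) now give an $f$ with
\[
W_f-1_DW_\varphi\lesssim e^{\nu(V+\Lambda)} .
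\]
By Lemma \ref{lem:profile}(iii), $W_f\lesssim e^{\nu(V^*+\Lambda)}$ throughout $\overline\CH$ if $\ell$ and $h$ are small. Lemmas \ref{lem:inv}(ii) and \ref{lem:design} yield
\[
\int f\,dA^{\alpha,\beta}=\sum_kf_kA^{\alpha,\beta}_k\lesssim e^{\nu\Lambda}.
\]
By Lemma \ref{lem:design} and \eqref{eq:Lambda}, it remains to show that $f-\varphi\lesssim e^{\nu(\Pi+\Lambda)}$.

For $s<e^{-\nu}$ this follows from $\sum|f_k|\lesssim e^{\nu(\rho+\Lambda)}$. Otherwise we use \eqref{eq:inv} on the line $a=a(s)$. If this line misses $D$, Lemma \ref{lem:inv}(i) bounds $f$. In that case $|a-1|\ge ch$, so $\Pi(s)\ge V(a)\ge|\Lambda|$, and the bound holds for $\varphi$ too.

If the line meets $D$, then $a=1+O(h)$, and we apply \eqref{eq:inv} to $f-\varphi$. Besides the term covered by Lemma \ref{lem:inv}(i), we must estimate the integral of $|ZW_\varphi|$ over $|b-2p_0|\ge\ell$. For bounded $b$ in this range, the phase in \eqref{eq:mellin} is not stationary at $s=1/2$, and a small deformation of the path gives $ZW_\varphi\lesssim e^{-c(\ell)\nu}$. For large $b$, use $|W_\varphi|\le\sum|\varphi_k|\le e^{2\nu p}$ and the decay of $Z$. The integral is thus $\lesssim e^{-c(\ell)\nu}$, which suffices for small $h$.
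\end{proof}

So far only the positivity of two-point sums has been used. The next lemma uses sums of many points of the design. Let $\hat\sigma(z)=\int e^{2\nu z\xi}\,d\sigma$. This is a normalized Bessel function, and its product formula gives
\begin{equation}\label{eq:bessel}
\log\hat\sigma(z)=\nu z^2+O(\nu|z|^4+1),\qquad|z|\le1/4 .
\end{equation}

\begin{lem}\label{lem:lattice}
There is an $r=r(\tau)>0$ with the following property. Suppose that $\mu$ is invariant under $x\mapsto-x$, that $p\to p_0$, and that $|\int e^{2i\nu p\xi}dA|\gtrsim1$. Then, for every $\varepsilon>0$, there is a convex combination $\mathcal B(z)$ of the functions $\int e^{2\nu(ip+z)\xi}\,dA^{\alpha,\beta}$ such that
\[
\mathcal B(0)\gtrsim1\qquad\text{and}\qquad\mathcal B(z)\lesssim e^{2\varepsilon\nu}|\hat\sigma(z)|\quad\text{for }|z|\le r .
\]
\end{lem}

\begin{proof}
Put $\hat\mu(X)=\int e^{2\nu\la X,x\ra}d\mu(x)$ for $X\in\CC^d$. Choose $r$ so small that $\sum_{n>t/2}(2\nu r)^n/n!\le e^{-\nu}$ for large $d$. The design property and \eqref{eq:bessel} give, after decreasing $r$ if necessary,
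\begin{equation}\label{eq:decay}
|\hat\mu(iX)|\le Ce^{-\nu|X|^2/2},\qquad X\in\RR^d,\ |X|\le r .
\end{equation}

Let $T_z$ be the operator on $L^2(\mu)$ with kernel
\[
e^{2\nu z\xi}=\sum_ke_k(z)D_kR_k,
\]
where $D_k$ is the dimension of the space of spherical harmonics of degree $k$. Here $e_0=\hat\sigma$. The Bessel recurrence shows that the ratios $\varrho_k=e_{k+1}/e_k$ satisfy $\varrho_k=\nu z/(d/2+k+\nu z\varrho_{k+1})$. As they tend to zero, downward induction gives $|\varrho_k|\le1$ for $|z|\le r$.

For $k\le t/2$, the kernels $D_kR_k$ define mutually orthogonal projections on $L^2(\mu)$. The remaining terms have total norm at most $e^{-\nu}$. Hence
\begin{equation}\label{eq:Tz}
\|T_z\|\le2|\hat\sigma(z)|,\qquad|z|\le r .
\end{equation}

Let $M$ be a large even integer. Let $y_1,\dots,y_M$ be independent with distribution $\mu$, and put $Y=y_1+\dots+y_M$. The function $\hat\mu(ipx)$ is real, so Jensen's inequality gives
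\[
\mathbb E\,\hat\mu(ipY)=\int\hat\mu(ipx)^Md\mu(x)\ge\Big(\int e^{2i\nu p\xi}dA\Big)^M=:2\gamma\gtrsim1 .
\]
Thus $Y$ lies in $\mathcal S=\{X\in\RR^d:|X|\le M,\ |\hat\mu(ipX)|\ge\gamma\}$ with probability at least $\gamma$.

We show that $\mathcal S$ consists of few clusters. Let $\delta=\varepsilon/(2p)$, and let $X_1,\dots,X_n\in\mathcal S$ be $\delta$-separated points in a ball of radius $r/(2p)$. With suitable signs, $n\gamma\le\int|\sum_j\pm e^{2i\nu p\la X_j,x\ra}|\,d\mu$. By the Cauchy--Schwarz inequality and \eqref{eq:decay},
\[
n^2\gamma^2\le n+Cn^2e^{-\nu p^2\delta^2/2},
\]
so that $n\le2/\gamma^2\lesssim1$. Consequently, $\mathcal S$ can be partitioned into $\lesssim(CM)^d$ cells $Q$, each within distance $\delta$ of a point $X_Q$. The constant $C$ depends only on $\tau$.

Let $P_Q=\mathbb P(Y\in Q)$, and let $E_Q$ be the set of $y$ with $\mathbb P(Y\in Q\mid y_1=y)>e^{\varepsilon\nu}P_Q$. By Markov's inequality, $\mu(E_Q)\le e^{-\varepsilon\nu}$. The probability that some $E_Q$ contains all the $y_i$ is therefore $\lesssim(CM)^de^{-\varepsilon M\nu}$. We fix $M$ so that this is exponentially small. By symmetry, the event
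\[
\mathcal G=\{Y\in Q\text{ and }y_1\notin E_Q\text{ for some }Q\}
\]
has probability at least $\gamma/(2M)$.

Let $\epsilon$ be the indicator of $\mathcal G$ multiplied by the sign of $\hat\mu(ipY)$, and define
\[
\mathcal B(z)=\mathbb E\,[\epsilon\,\hat\mu(ipY+zy_1)] .
\]
Conditioning on $y_2,\dots,y_M$ shows that $\mathcal B$ has the required form. Also $\mathcal B(0)\ge\gamma^2/(2M)$.

To bound $\mathcal B(z)$, expand $e^{2i\nu p\la x,Y-X_Q\ra}$ in a power series. The contribution of $Q$ is
\[
\sum_{n\ge0}\frac{(2i\nu p)^n}{n!}\int e^{2i\nu p\la x,X_Q\ra}\big\la x^{\otimes n},(T_zv_n)(x)\big\ra\,d\mu(x),
\]
where $v_n(y)=\mathbb E[\epsilon\,1_{Y\in Q}(Y-X_Q)^{\otimes n}\mid y_1=y]$. The definition of $\mathcal G$ gives $|v_n|\le\delta^ne^{\varepsilon\nu}P_Q$. The bound \eqref{eq:Tz} also holds for functions with values in a Hilbert space. So the contribution is at most $2e^{2\varepsilon\nu}|\hat\sigma(z)|P_Q$. Summing over $Q$ completes the proof.
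\end{proof}

Combining the last two results gives the new constraint.

\begin{prop}\label{prop:nobias}
If the weighted $t$-designs $\mu$ are invariant under $x\mapsto-x$, there are $\delta_0,c>0$ such that, for large $d$,
\[
\Big|\iint e^{2i\nu p\la x,y\ra}\,d\mu(x)\,d\mu(y)\Big|\le e^{-c\nu}\qquad\text{whenever }|p-p_0|\le\delta_0 .
\]
\end{prop}

\begin{proof}
Otherwise the hypothesis of Lemma \ref{lem:lattice} holds along a subsequence. The function $\mathcal B/\hat\sigma$ is holomorphic and $\lesssim e^{2\varepsilon\nu}$ for $|z|\le r$, and it is $\gtrsim1$ at $0$.

Fix a small $h\in(0,r)$. By Proposition \ref{prop:cubic} and \eqref{eq:bessel}, $\mathcal B/\hat\sigma\lesssim e^{-ch^3\nu}$ on the segment $[-ih,-ih/2]$. This segment has harmonic measure $\varpi>0$ at $0$ in the slit disc. Neither $c$ nor $\varpi$ depends on $\varepsilon$. The two-constants theorem gives $\mathcal B(0)\lesssim e^{(2\varepsilon-\varpi ch^3)\nu}$, which is a contradiction for small $\varepsilon$.
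\end{proof}

We can now prove the main theorem, in the following equivalent form.

\begin{thm}\label{thm:main2}
For every sequence of weighted $t$-designs with $t/d\to\tau$, there is a $c>0$ such that $A(\{0\})\le e^{-\nu(\rho+c)}$ for large $d$.
\end{thm}

Indeed, $A(\{0\})=\sum_x\mu(\{x\})^2$. If Theorem \ref{thm:main} failed for every $\varepsilon$, then, after lowering $t$ where necessary, we would obtain a sequence contradicting Theorem \ref{thm:main2}.

\begin{proof}
Symmetrizing $\mu$ reduces $A(\{0\})$ by a factor of at most $2$, so we may use Proposition \ref{prop:nobias}. We shall construct a real $f$ such that $f(0)\sim e^{\nu\rho}$, $\int f\,dA$ is exponentially small, and $\int_{s>0}f\,dA\ge-e^{-c\nu}$.

\smallskip\noindent
\emph{Step 1: a localized form of Proposition \ref{prop:nobias}.}
Let $\delta_1>0$ be small and $n=\lceil\delta_1^2\nu\rceil$. Choose a cutoff $0\le\chi(\xi)\le1$ that equals $1$ for $|\xi|\le\delta_1$, vanishes for $|\xi|\ge2\delta_1$, and satisfies $|\chi^{(j)}|\le(Cn/\delta_1)^j$ for $j\le n$. An $(n+1)$-fold convolution of interval averages produces such a cutoff. We claim that
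\begin{equation}\label{eq:local}
\int\frac{\chi\,s^{-i\nu b}}{s\sigma'(s)}\,dA\lesssim e^{-\delta_1^2\nu}\qquad\text{for }\big||b|-2p_0\big|\le\delta_1 .
\end{equation}
By conjugation, assume $b>0$. Write the integrand as $e^{2i\nu p_0\xi}\chi w$. The function $w$ is holomorphic and $\lesssim e^{C\delta_1^2\nu}$ for $|\xi|\le4\delta_1$. Cauchy's estimates give $(\chi w)^{(n)}\lesssim(C\delta_1\nu)^n$. Hence
\[
\chi w=\int_\RR\hat w(p)e^{2i\nu p\xi}\,dp,\qquad
\hat w(p)\lesssim\min\{e^{C\delta_1^2\nu},(C\delta_1/|p|)^n\}.
\]
Use Proposition \ref{prop:nobias} for $|p|\le\delta_0$ and the trivial bound elsewhere. The integral in \eqref{eq:local} is $\lesssim e^{(C\delta_1^2-c)\nu}+(C\delta_1/\delta_0)^n$, which proves the claim. We fix such a $\delta_1$ with $\delta_1<\frac12-s_0$.

\smallskip\noindent
\emph{Step 2: the test function.}
Fix $b_1\in(2p_0,b_0)$. Let $J\subset(0,b_1)$ be an open interval around $2p_0$, so short that $|b-2p_0|\le\delta_1$ and $|1-2S_-(1+ib)|\le\delta_1/4$ on $J$.

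Let $\beta\ge0$ be a nonzero smooth even function of $b$, supported in $\pm J$. Expand it on $[-b_1,b_1]$ as $\sum\beta_n\cos k_nb$, where $k_n=(n+\frac12)\pi/b_1$. The real part of $\sum\beta_n\sinh(k_n\omega)/\sinh k_n$ is harmonic in $(0,1)\times(-b_1,b_1)$. It equals $\beta$ on the right side and vanishes on the other three sides. By Hopf's lemma, its normal derivative at $0$ is positive.

Take a small $\vartheta>0$, then a long partial sum $m_0$ of this series, and put
\[
m(\omega)=m_0(\omega)-\vartheta(2\omega-\omega^2).
\]
Then $m(0)=0$, $m'(0)>0$, $m''(0)=2\vartheta$, and $\Re m(ib)=-\vartheta b^2$. For a small $\delta>0$, let $D=[-\delta,1+\delta]\times[-b_1,b_1]$. We have $\Re m<0$ on the left, top and bottom sides of $D$, and on the set
\[
\{|a-1|\le2\delta,\ |b|\le b_1,\ |b|\notin J\}.
\]

Let $G=\rho+\int_0^\omega\log E\,d\omega$, continued across $I$ from the left, and continue $S$ in the same way. We take $\delta$ so small that $G$ is holomorphic on $[-2\delta,1+2\delta]\times[-b_1,b_1]$, and that
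\begin{equation}\label{eq:nearhalf}
|1-2S|\le\delta_1/2\qquad\text{for }|a-1|\le2\delta,\ |b|\in J .
\end{equation}
On this rectangle, $\Re G=V$ for $a\le1$, and $\Re G\le V-c(a-1)$ for $a\ge1$.

For a small $\varepsilon>0$, put $W^\flat=e^{\nu(G+\varepsilon m)}$. On $\partial D$ we have $\Re(G+\varepsilon m)\le V-c_1\varepsilon$, with $c_1>0$ independent of $\varepsilon$. Lemmas \ref{lem:glue} and \ref{lem:inv}(ii) give an $f$ with
\begin{equation}\label{eq:f}
W_f-1_DW^\flat\lesssim e^{\nu(V-c_1\varepsilon)} .
\end{equation}
Replacing $f$ by its real part, we may assume that it is real. Note that $f(0)=W_f(0)\sim e^{\nu\rho}$.

\smallskip\noindent
\emph{Step 3: the coefficients.}
Since $V(1)=0$ and $m(1)<0$, the coefficient $f_0=W_f(1)$ is exponentially small.

For $k>t$, take the contour in \eqref{eq:coef} along the imaginary axis, passing to the left of $0$ on a semicircle of small radius $r_0$. On the semicircle, $\Re m\le-\vartheta r_0^2/2$. There we also have $|1/B_k(\omega)|\le|B_t(-\omega)|$, and Lemma \ref{lem:V} and reflection give
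\[
V(\omega)-g_{K_0}(-\omega)=\rho+O(r_0^3).
\]
Choosing $r_0$ small in terms of $\varepsilon$, we obtain $f_k\lesssim e^{\nu(\rho-c)}$. Lemma \ref{lem:design} and the tail estimate in Lemma \ref{lem:inv}(ii) now give
\begin{equation}\label{eq:total}
\int f\,dA=f_0+\sum_{k>t}f_kA_k\lesssim e^{-c\nu}.
\end{equation}

\smallskip\noindent
\emph{Step 4: the values for $s\ge S(1-\delta/2)$.}
For $s\ge e^{-\nu}$, let $f^\flat(s)$ be the contribution of $1_DW^\flat$ to \eqref{eq:inv} on the line $a=a(s)$. By \eqref{eq:f} and Lemma \ref{lem:inv}(i),
\begin{equation}\label{eq:rem}
f-f^\flat\lesssim e^{\nu(\Pi-c_1\varepsilon)} .
\end{equation}
Suppose that $a(s)\ge1-\delta/2$. If $a(s)>1+\delta$, then $f^\flat=0$. Otherwise, the part $|b|\notin J$ of the line contributes $\lesssim e^{\nu(\Pi-c\varepsilon)}$, because $\Re m<0$ there. It remains to treat the two arcs $|b|\in J$.

The $a$-derivative of $\Re G+\zeta-a\log s$ is $\log|S|-\log s$. If $|\xi|\ge\delta_1$, it has constant sign and is bounded away from zero in the region \eqref{eq:nearhalf}. Shift both arcs horizontally by $C\varepsilon$ in the direction of decrease, with $C$ large enough to outweigh the factor $e^{\nu\varepsilon m}$. On the horizontal connecting segments, $\Re m<0$. Thus $f^\flat\lesssim e^{\nu(\Pi-c\varepsilon)}$ for $|\xi|\ge\delta_1$, which covers $(1-\chi)f^\flat$.

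On the support of $\chi$ we have $a(s)=1$, and $ZW^\flat\lesssim e^{C\varepsilon\nu}$ on the arcs. By \eqref{eq:local}, their contribution to $\int\chi f^\flat\,dA$ is $\lesssim e^{(C\varepsilon-\delta_1^2)\nu}$. Together with Lemma \ref{lem:design}, this shows that the integral of $f$ against $A$ over $s\ge S(1-\delta/2)$ is exponentially small when $\varepsilon$ is small.

\smallskip\noindent
\emph{Step 5: the values for $s<S(1-\delta/2)$.}
We have $|R_k'|\le\lambda_k/\nu$. Since $W_f\lesssim e^{\nu\rho}$ on the imaginary axis, also $\sum\lambda_k|f_k|\lesssim e^{\nu\rho}$. Hence $f(s)>0$ for $s<e^{-\nu}$.

For the other values of $s$, put $w=\nu\omega$. By Stirling's formula, $ZW^\flat$ is a positive constant times $\Gamma(w)\nu^{-w}e^{\nu\Xi(\omega)}$. Here $\Xi$ is holomorphic on $D$ and real on the real axis, and
\[
\Xi'=\log(S/\omega)+\varepsilon m'+o(1).
\]
Let $a$ solve $\log a+\Xi'(a)=\log s$. Then $a=a(s)(1+O(\varepsilon))\le1-\delta/4$. Move the segment defining $f^\flat$ to $\Re\omega=a$. The horizontal connecting segments contribute $\lesssim e^{\nu(\Pi-c_1\varepsilon+O(\varepsilon^2))}$. With $X=\nu a$, the new vertical segment contributes a positive multiple of
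\begin{equation}\label{eq:pos}
\frac1{2\pi i}\int_{X-i\nu b_1}^{X+i\nu b_1}\Gamma(w)X^{-w}Q(w)\,dw,\qquad
Q=e^{\nu[\Xi(\omega)-\Xi(a)-\Xi'(a)(\omega-a)]}.
\end{equation}
We show that \eqref{eq:pos} is positive for large $d$.

For $v\ge0$, the partial fraction expansion of $\Gamma'/\Gamma$ gives $\partial_v\log|\Gamma(X+iv)|\le-\arctan(v/X)$. At $v=\nu b$, the $v$-derivative of the logarithm of the modulus of the integrand is therefore at most $-\arg S(a+ib)+O(\varepsilon b)$.

By Lemma \ref{lem:V}(i) and $S(\omega)\sim\omega/K_0^2$ at $0$,
\[
\arg S(a+ib)\ge c\min\{b/a,1\},\qquad 0<a\le1-\delta/4,\quad 0\le b\le b_1 .
\]
For small $\varepsilon$, the modulus of the integrand is thus at most its value at $v=0$ times $\exp(-c\min\{v^2/X,|v|\})$.

It suffices to consider sequences along which $a$ converges and $X$ has a finite or infinite limit. If $X\to\infty$, put $v=v'\sqrt X$ and divide the integrand by its value at $v=0$. It converges dominatedly to a Gaussian in $v'$, because $1+a\Xi''(a)=aS'(a)/S(a)+O(\varepsilon)$ is bounded away from zero. If $X\to X_0<\infty$, move the segment to $\Re w=-1/2$, past the pole at $0$. Then $Q\to1$ pointwise, and $\Gamma Q$ still decays exponentially in $|v|$. The Mellin--Barnes formula for the exponential shows that \eqref{eq:pos} tends to $e^{-X_0}$. In both cases \eqref{eq:pos} is eventually positive.

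With \eqref{eq:rem}, this gives $f\ge-e^{\nu(\Pi-c)}$ for $s<S(1-\delta/2)$. Lemma \ref{lem:design}, Step 4 and \eqref{eq:total} now yield $f(0)A(\{0\})\lesssim e^{-c\nu}$. Since $f(0)\sim e^{\nu\rho}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
By Carath\'eodory's theorem, the sphere of unit scalars of $\FF$ carries a weighted $(2t+1)$-design with $O(t^{m-1})$ points. Multiply unit representatives of a projective $t$-design by these scalars. The average over all unit scalars of a polynomial of degree at most $2t+1$ is a projective polynomial of degree at most $t$. So we obtain a weighted $(2t+1)$-design on $\mathbb S^{mn-1}$, and
\[
N(mn,2t+1)\le Ct^{m-1}N_\FF(n,t).
\]

Next, regard a feasible kernel of the projective linear program as a kernel on $\mathbb S^{mn-1}$, and average it over $O(mn)$. This preserves its nonnegativity, its mean and its value on the diagonal. The zonal kernel of projective degree $k$ becomes a positive multiple of $R_{2k}$. Hence $\LP_\FF(n,t)\le\LP(mn,2t+1)$. Both assertions follow from Theorem \ref{thm:main} and Corollary \ref{cor:LP}.
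\end{proof}

We close with a remark on the size of $N(d,t)$. Carath\'eodory's theorem bounds it by the dimension of the space of spherical polynomials of degree at most $t$. For $t/d\to\tau$, we therefore have
\[
R(\tau)<\liminf\frac{\log N(d,t)}d\le\limsup\frac{\log N(d,t)}d\le H(\tau).
\]
The true exponent, if it exists, remains unknown.

\end{document}
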